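\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lessapprox}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cR}{\mathcal R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Critical-norm scattering outside a convex obstacle]{The critical norm conjecture for the defocusing 3d NLS outside a strictly convex obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $iu_t+\Delta_\Omega u=|u|^\alpha u$ with Dirichlet boundary condition outside a smooth, compact, strictly convex obstacle in $\R^3$. For every $s_c=\frac32-\frac2\alpha\in(0,\frac32)$, we prove that a solution which stays bounded in $\dot H^{s_c}_D(\Omega)$ is global and scatters. Its scattering norm is at most exponential in a power of the bound. This settles a conjecture of Liu, Song and Zheng, who obtained scattering for $s_c\ge\frac12$ by assuming the corresponding conjecture on $\R^3$.

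The proof does not use concentration compactness. Its main step shows that a bubble at an extreme scale must be fed by the linear evolution of the data. For this we combine the dispersive estimate of Ivanovici and Lebeau with an interaction Morawetz inequality for the solution minus a linear wave. When $s_c<\frac12$, we also prove a long-time Strichartz estimate with time exponent close to one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^3$ be the complement of a smooth, compact obstacle which is strictly convex, in the sense that its second fundamental form is positive definite. This paper concerns the long-time behavior of solutions to
\begin{equation}\label{NLS}
iu_t+\Delta_\Omega u=|u|^\alpha u,\qquad u(0)=u_0,\qquad u|_{\partial\Omega}=0,
\end{equation}
where $\alpha>\frac43$ and $\Delta_\Omega$ is the Dirichlet Laplacian. The data belong to $\dot H^{s_c}_D(\Omega)$, the completion of $C_c^\infty(\Omega)$ for the norm $\|(-\Delta_\Omega)^{s_c/2}f\|_{L^2}$, where $s_c=\frac32-\frac2\alpha$. This norm is preserved by the map
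\begin{equation}\label{scaling}
u(t,x)\mapsto\lambda^{2/\alpha}u(\lambda^2t,\lambda x),
\end{equation}
which sends solutions on $\Omega$ to solutions on $\lambda^{-1}\Omega$. In our range, a conservation law controls it only when $s_c=1$.

\begin{definition}[Solution]\label{Dsol}
A \emph{solution} on an interval $I$ is a function $u$ that belongs to $C_t\dot H^{s_c}_D\cap L^{5\alpha/2}_{t,x}$ on compact subintervals and satisfies, for all $t,t_0\in I$,
\[
u(t)=e^{i(t-t_0)\Delta_\Omega}u(t_0)-i\int_{t_0}^te^{i(t-\tau)\Delta_\Omega}(|u|^\alpha u)(\tau)\,d\tau .
\]
A global solution \emph{scatters} if $e^{-it\Delta_\Omega}u(t)$ converges in $\dot H^{s_c}_D(\Omega)$ as $t\to\pm\infty$.
\end{definition}

The exterior Cauchy problem was developed by Burq--G\'erard--Tzvetkov \cite{BGT}, Planchon--Vega \cite{PV}, Ivanovici \cite{I1} and Ivanovici--Planchon \cite{IP}. Killip--Visan--Zhang \cite{KVZ1} proved large-data scattering for $s_c=1$, using the Euclidean theorem of Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT2}.

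On $\R^3$, a bound on the critical norm is expected to replace the missing conservation law; see \cite{KV}. This was shown by Kenig--Merle \cite{KM} for $s_c=\frac12$. Murphy treated $\frac12\le s_c\le\frac34$ in \cite{M1}, and radial solutions in the remaining cases in \cite{M2}. Recently Liu--Xu \cite{LX} removed the radial assumption for $\frac34<s_c<1$, adapting work of Su--Zhao \cite{SZ} on the focusing quintic equation. In the energy-supercritical range some hypothesis is needed in general, since defocusing solutions can blow up \cite{BCGS}.

Liu--Song--Zheng \cite{LSZ} formulated the exterior version of this problem.

\begin{conjecture}[\cite{LSZ}]\label{C}
For $\alpha>\frac43$, every maximal-lifespan solution of \eqref{NLS} that is bounded in $\dot H^{s_c}_D(\Omega)$ is global and scatters.
\end{conjecture}

Their main theorem deduces Conjecture \ref{C} from its Euclidean counterpart when $\frac12\le s_c<\frac32$. Table \ref{tab} shows what this gives together with the results above.

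\begin{table}[h]
\caption{Earlier results on Conjecture \ref{C}}\label{tab}
\begin{tabular}{|c|l|}\hline
$0<s_c<\frac12$& open, even assuming the Euclidean conjecture\\\hline
$\frac12\le s_c<1$& \cite{LSZ}, combined with \cite{KM,M1,LX}\\\hline
$s_c=1$& \cite{KVZ1}\\\hline
$1<s_c<\frac32$& \cite{LSZ}, conditional on the Euclidean conjecture\\\hline
\end{tabular}
\end{table}

We prove the conjecture in the whole range, with an explicit bound.

\begin{theorem}\label{T1}
Let $s_c\in(0,\frac32)$. There is $C=C(\alpha,\Omega)$ with the following property. If $E\ge2$ and $u$ is a solution of \eqref{NLS} on an interval $I$ with $\sup_{t\in I}\|u(t)\|_{\dot H^{s_c}_D}\le E$, then
\[
\|u\|_{L^{5\alpha/2}_{t,x}(I\times\Omega)}+\|(-\Delta_\Omega)^{s_c/2}u\|_{L^2_tL^6_x(I\times\Omega)}\le\exp(E^C).
\]
In particular, Conjecture \ref{C} holds.
\end{theorem}

\begin{remark}
No large-data theorem on $\R^3$ is assumed or quoted. For $\alpha=4$, the hypothesis follows from conservation of energy, so Theorem \ref{T1} makes the spacetime bound of \cite{KVZ1} explicit.
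\end{remark}

\begin{remark}
As in \cite{LSZ}, we use the linear dispersive estimate of Ivanovici--Lebeau (Theorem \ref{Tdisp}). It is published for strictly convex obstacles in the short note \cite{IL}, where the proof is outlined. The detailed account \cite{I2} treats the ball. We need no other information about diffraction.
\end{remark}

\subsection{Outline of the proof of Theorem \ref{T1}}
We say that $u$ has a bubble at frequency $N$ when $N^{-2/\alpha}\|P_Nu(t)\|_{L^\infty}$ exceeds a small threshold. On a given time interval, we single out the lowest bubble frequency if $s_c\ge\frac12$, and the highest if $s_c<\frac12$. The main step shows that such a bubble can occur only when the linear evolution of the data is active at a nearby time and frequency.

By the Strichartz estimate, this limits the number of these bubbles. It also shows that each extreme frequency retains a share of the critical norm throughout the interval. A nested-interval argument, in the spirit of Bourgain \cite{B2}, Tao \cite{T} and \cite{CKSTT2}, then gives Theorem \ref{T1}.

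For the main step we use the interaction Morawetz inequality of \cite{CKSTT1}. We apply it to the solution minus a low-frequency linear wave, a function of finite mass. As in \cite{PV,IP}, a one-particle weight controls the boundary term. The same weight absorbs the large gradient of the linear wave near the obstacle.

For $s_c\ge\frac12$, we couple this inequality to an $L^1_x$ bound for the nonlinearity and conclude with the mass. The closest earlier arguments are the additional decay of Killip--Visan \cite{KV} and the coupled estimates of \cite{SZ,LX}, which concern $\R^3$ and $s_c\le1$. Subtracting a linear wave, rather than projecting to high frequencies, lets us exploit the full $|t|^{-3/2}$ decay and reach all $s_c<\frac32$.

For $s_c<\frac12$, we prove a long-time Strichartz estimate, a type of estimate introduced by Dodson \cite{D}. Ours controls almost two derivatives, almost in $L^1_tL^6_x$. With the Morawetz inequality, it shows that the average size of the solution over a time $T$ is smaller than $T^{-1/2}$ by a power of $T$. A modified energy, in the tradition of \cite{B1,CKSTT1}, then shows that no bubble can form.

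Section \ref{S2} collects the linear and local theory. Section \ref{S3} proves the Morawetz inequality, and Section \ref{S4} reduces Theorem \ref{T1} to the main step. Sections \ref{S5} and \ref{S6} carry out that step in the two ranges of $s_c$.

\section{Preliminaries}\label{S2}

\subsection{Notation and useful lemmas}
From now on,
\[
s=s_c,\quad \kappa=\tfrac2\alpha=\tfrac32-s,\quad p=\tfrac{3\alpha}2,\quad A=-\Delta_\Omega,\quad U(t)=e^{-itA},\quad F(z)=|z|^\alpha z.
\]
We write $\|\cdot\|_r$ for the $L^r(\Omega)$ norm, set $\langle f,g\rangle=\int f\bar g$, and extend functions by zero to $\R^3$. The origin is an interior point of the obstacle. The letters $L,M,N$ denote dyadic numbers.

Constants may depend on $\alpha$ and $\Omega$. The estimates of Sections \ref{S2} and \ref{S3} are scale invariant, so \emph{their constants are the same for all dilates of $\Omega$}.

\begin{theorem}[Equivalence of Sobolev norms, \cite{KVZ2}]\label{Teq}
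If $1<r<\infty$ and $0\le\sigma<\min\{1+\frac1r,\frac3r\}$, then $\|A^{\sigma/2}f\|_r\sim\||\nabla|^\sigma f\|_{L^r(\R^3)}$ for $f\in C_c^\infty(\Omega)$.
\end{theorem}

In particular, $\|f\|_p\lesssim\|f\|_{\dot H^s_D}$, and $\|\nabla f\|_r\sim\|A^{1/2}f\|_r$ for $1<r<3$.

\begin{theorem}[Dispersive estimate, \cite{IL}]\label{Tdisp}
For $t\ne0$, $\|U(t)f\|_\infty\lesssim|t|^{-3/2}\|f\|_1$.
\end{theorem}

By \cite{KT}, the homogeneous and inhomogeneous Strichartz estimates follow for all admissible pairs $(q,r)$, that is, $\frac2q+\frac3r=\frac32$ with $2\le q\le\infty$.

\begin{lemma}[Local smoothing, {\cite[Lemma 2.13]{KVZ1}}]\label{Lls}
For $z\in\R^3$ and $R>0$,
\[
\int_\R\int_\Omega|\nabla U(t)f|^2\langle (x-z)/R\rangle^{-3}\,dx\,dt\lesssim R\|f\|_2\|\nabla f\|_2 .
\]
\end{lemma}

\subsection{Littlewood--Paley theory on exterior domains}
Fix a smooth even $\phi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set
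\[
P_{\le N}=\phi(\sqrt A/N),\qquad P_N=P_{\le N}-P_{\le N/2},\qquad P_{>N}=1-P_{\le N}.
\]
We write $f_N=P_Nf$, and similarly for the other projections. For a solution $u$, we put $F_N=P_NF(u)$.

The Dirichlet heat kernel is dominated by the Euclidean one, and $\cos(t\sqrt A)$ has finite speed of propagation. These facts give the standard kernel bound
\begin{equation}\label{kernel}
|\psi(\sqrt A/N)(x,y)|\lesssim_\psi N^3\langle N(x-y)\rangle^{-4}\qquad\text{for even }\psi\in C_c^\infty(\R).
\end{equation}
Hence Bernstein's inequalities hold for all exponents in $[1,\infty]$, with powers of $A$ in place of derivatives. Together with Theorem \ref{Tdisp}, they yield
\begin{equation}\label{disp6}
\|U(t)f_N\|_6\lesssim\min\{N^2,|t|^{-1}\}\|f_N\|_{6/5}\lesssim N^{1/2}\min\{N^2,|t|^{-1}\}\|f_N\|_1 .
\end{equation}

\begin{lemma}\label{Llin}
\emph{(i)} If $f=P_{\le2L}f$, then $|\nabla f(x)|\lesssim(L+|x|^{-1})\|f\|_\infty$ on $\Omega$.

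\emph{(ii)} If $Q$ is a cube of side $R\ge1/N$ and $2\le q\le\infty$, then
\[
\|1_QU(t)f_N\|_{L^q_tL^2_x}\lesssim(R/N)^{1/q}\|f\|_2 .
\]
\end{lemma}

\begin{proof}
(i) Let $\varrho=c\min\{L^{-1},|x|\}$ with $c$ small. If $B(x,\varrho)$ meets $\partial\Omega$, then $\varrho$ is small compared with the obstacle. The interior or boundary gradient estimate for the Dirichlet problem therefore gives, with a uniform constant,
\[
|\nabla f(x)|\lesssim\varrho^{-1}\|f\|_\infty+\varrho\|Af\|_\infty.
\]
It remains to use $\|Af\|_\infty\lesssim L^2\|f\|_\infty$.

(ii) By interpolation, we may take $q=2$. Let $\|f\|_2=1$ and $v=U(t)f_N$, and let $\chi$ be the weight in Lemma \ref{Lls}, centered in $Q$. Write $v=-\Delta A^{-1}v$ and integrate by parts. With all norms in $L^2_{t,x}$,
\[
\|\chi^{1/2}v\|^2\lesssim\big(\|\chi^{1/2}\nabla v\|+R^{-1}\|\chi^{1/2}v\|\big)\|\chi^{1/2}\nabla A^{-1}v\| .
\]
Lemma \ref{Lls} now gives $\|\chi^{1/2}v\|^2\lesssim R/N+R^{-1}N^{-3}\lesssim R/N$.
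\end{proof}

When $s<\frac12$, we define $\rho$, $\vartheta\in(\frac5{12},\frac12)$ and $r_*\in(\frac{12}5,3)$ by
\begin{equation}\label{rho}
\rho=2-\tfrac s4,\qquad(2-s)(1-\vartheta)=1-\tfrac s4,\qquad\tfrac1{r_*}=\tfrac{1-\vartheta}2+\tfrac\vartheta6 .
\end{equation}

\begin{lemma}[Nonlinear estimates]\label{Lnl}
Let $\|f\|_{\dot H^s_D}\le E$ and $v=f_{\le N}$.

\emph{(i)} If $s\ge\frac12$, then
\[
\sup_{M\ge N}\|P_MF(f)\|_1\lesssim\|f_{>N}\|_{\alpha+1}^{\alpha+1}+EN^{-s}\|v\|_{2\alpha}^\alpha\lesssim E^{\alpha+1}N^{\frac12-s}.
\]

\emph{(ii)} If $s<\frac12$, then $\|F(v)\|_6+\|AF(v)\|_{6/5}\lesssim\|v\|_{\dot H^s_D}^\alpha\|Av\|_6$.
\end{lemma}

\begin{proof}
The function $v$ is smooth up to the boundary, has bounded derivatives, and vanishes on $\partial\Omega$. As $\alpha>1$, we have $F(v)\in C^2\cap H^1_0$ and
\begin{equation}\label{DF}
|\Delta F(v)|\lesssim|v|^\alpha|\Delta v|+|v|^{\alpha-1}|\nabla v|^2.
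\end{equation}
The bounds below show in particular that $F(v)$ is in the domain of $A$.

(i) Integrate the inequality
\[
\Delta|v|^{\alpha+1}\ge(\alpha+1)\big(|v|^{\alpha-1}|\nabla v|^2-|v|^\alpha|\Delta v|\big)
\]
against a cutoff at radius $R$. Since $v\in L^p$, the left side contributes $O(R^{-1-\kappa})$. Letting $R\to\infty$, we obtain
\[
\|AF(v)\|_1\lesssim\||v|^\alpha\Delta v\|_1\lesssim EN^{2-s}\|v\|^\alpha_{2\alpha}.
\]
Moreover, $\|F(f)-F(v)\|_1\lesssim\|f_{>N}\|^{\alpha+1}_{\alpha+1}+\|v\|^\alpha_{2\alpha}\|f_{>N}\|_2$. These two bounds give the first inequality. The second follows from Bernstein's inequality and interpolation, since $2\le\alpha+1\le p$.

(ii) Both sides behave in the same way under dilation and under multiplication by constants. We may thus assume $\|v\|_{\dot H^s_D}=\|Av\|_6=1$. Then
\[
\|v_M\|_\infty\lesssim\min\{M^\kappa,M^{-3/2}\},\qquad M\|v_M\|_{r_*}\lesssim\min\{M^{1-s+\vartheta},M^{-s/4}\}.
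\]
Hence $\|\nabla v\|_{r_*}\lesssim1$, and $\|v\|_r\lesssim1$ for $p\le r\le\infty$. The exponent defined by $\frac{\alpha-1}r=\frac56-\frac2{r_*}$ satisfies $r>6(\alpha-1)>p$. H\"older's inequality and \eqref{DF} finish the proof.
\end{proof}

\subsection{Strichartz estimates and local well-posedness}
Let
\[
\|u\|_{S(J)}=\|A^{s/2}u\|_{L^\infty_tL^2_x\cap L^2_tL^6_x(J\times\Omega)},\qquad r_1=\tfrac{6(\alpha+1)}{3\alpha-1},\qquad r_2=\tfrac{3\alpha(\alpha+1)}2 .
\]
The pair $(\alpha+1,r_1)$ is admissible, $\frac3{r_1}-\frac3{r_2}=s$, and $\frac\alpha{r_2}+\frac1{r_1}=\frac12$. By Theorem \ref{Teq} and Sobolev embedding, the $S(J)$ norm controls $L^{\alpha+1}_tL^{r_2}_x$ and $L^{5\alpha/2}_{t,x}$. Theorem \ref{Teq} and the Euclidean fractional chain and product rules give
\begin{equation}\label{chain}
\|A^{s/2}F(u)\|_{L^1_tL^2_x}\lesssim\|u\|^\alpha_{L^{\alpha+1}_tL^{r_2}_x}\|A^{s/2}u\|_{L^{\alpha+1}_tL^{r_1}_x}.
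\end{equation}
The usual contraction argument, with distances measured in $L^{\alpha+1}_tL^{r_1}_x$, produces local solutions of finite $S$ norm; compare \cite{LSZ}. For these, $F(u)\in L^1_tL^2_x$ locally in time, because $p\le2(\alpha+1)\le r_2$.

Every solution in the sense of Definition \ref{Dsol} is of this kind. Indeed, $F(u)$ lies locally in time in $L^{10/7}_{t,x}$ if $\alpha\le4$, and in $L^1_tL^2_x$ if $\alpha\ge4$. So the difference of two solutions with the same data lies in $L^{10/3}_{t,x}$, and it vanishes by the Strichartz and H\"older inequalities. Finally, \eqref{chain} shows that a maximal-lifespan solution with $\|u\|_{S(I)}<\infty$ is global and scatters.

\begin{lemma}\label{Lloc}
Let $u$ be a solution on a compact interval $J$, bounded by $E\ge2$ in $\dot H^s_D$, and let $0<\eta\le E^{-C}$ with $C$ large. Suppose that $\|u_N(t)\|_\infty\le\eta N^\kappa$ whenever $t\in J$ and $N^2|J|>\eta$. Then $\|u\|_{S(J)}\lesssim E$.
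\end{lemma}

\begin{proof}
By Bernstein's inequality, the frequencies with $N^2|J|\le\eta$ contribute $O(E\eta^{1/(\alpha+1)})$ to the $L^{\alpha+1}_tL^{r_2}_x$ norm. Choose an admissible pair $(q_0,r_0)$ with $r_1<r_0\le r_2$. For the other frequencies,
\[
\|u_N\|_{r_2}\lesssim N^{\frac2{\alpha+1}}\min\big\{E\eta^{1-2/r_2},\,N^{-2/q_0}\|A^{s/2}u\|_{r_0}\big\}.
\]
The sum over $N$ is $\lesssim(E\eta^{1-2/r_2})^{1-\theta}\|A^{s/2}u\|_{r_0}^\theta$, where $\theta=\frac{q_0}{\alpha+1}<1$. Thus \eqref{chain} gives, on every subinterval $J'$,
\[
\|u\|_{S(J')}\lesssim E+\eta^c(E+\|u\|_{S(J')})^{\alpha+1}.
\]
A continuity argument completes the proof.
\end{proof}

\section{An interaction Morawetz inequality}\label{S3}

Let $u$ be a solution on $J=[t_1,t_2]$. Given $L$ and $2L\le N\le\infty$, set
\begin{equation}\label{setup}
\ell(t)=U(t-t_1)u_{\le L}(t_1),\quad v=u_{\le N},\quad w=v-\ell,\quad e=P_{\le N}F(u)-F(v),
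\end{equation}
where $P_{\le\infty}$ is the identity. Then $w=P_{\le N}(u-\ell)$ and $iw_t+\Delta_\Omega w=F(v)+e$. Define
\[
h=|w|(|w|+|\ell|)^\alpha,\qquad\cR_N=\int_J\|\ell\|_\infty\|h\|_1\,dt .
\]
Since $F(u)\in L^1_tL^2_x$, we have $u-\ell\in C_tL^2_x$. Since $F(u)\bar u$ is real,
\begin{equation}\label{dmass}
\Big|\frac d{dt}\|u-\ell\|_2^2\Big|\le2\|\ell\|_\infty\big\||u|^\alpha(u-\ell)\big\|_1 .
\end{equation}
In particular,
\begin{equation}\label{mass}
\sup_J\|w\|_2^2\le\|u_{>L}(t_1)\|_2^2+2\cR_\infty .
\end{equation}

\begin{proposition}[Morawetz inequality]\label{PM}
Let $\fm=\|u_{>L}(t_1)\|_2^2+\cR_\infty+\cR_N$ and $\fp=\sup_J\|A^{1/4}w\|_2^2$. For $N<\infty$ and $2\le r<3$,
\begin{align*}
\int_J\|w\|_4^4\,dt\lesssim_r{}&\fm\Big(\fp+L\fm+L^{-2}\int_J\|\ell\|_\infty^{\alpha+2}dt\Big)\\
&+\fm\int_J\|e\|_{r'}\|\nabla w\|_r\,dt+\fp\int_J\|ew\|_1\,dt .
\end{align*}
If $s\ge\frac12$, this also holds for $N=\infty$, without the last two terms.
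\end{proposition}

\begin{proof}
Let $N<\infty$, so that $w$ is in the domain of every power of $A$. Let $n$ be the unit normal pointing into $\Omega$. Choose $C_*\ge1$ with $C_*x\cdot n\ge|x|$ on $\partial\Omega$. For $y\in\Omega$, put
\[
a_y(x)=|x-y|+C_*|x|,\qquad\mathcal M_y=2\int\nabla a_y\cdot\Im(\bar w\nabla w)\,dx .
\]
The weight $a_y$ is convex, $\partial_na_y\ge0$ on $\partial\Omega$, and $-\Delta^2a_y=8\pi\delta_y$ in $\Omega$. The $\dot H^{1/2}$ bound for the Morawetz action \cite{CKSTT1} and Theorem \ref{Teq} give $|\mathcal M_y|\lesssim\fp$.

Write $\{f,g\}=\Re(f\nabla\bar g-g\nabla\bar f)$. The momentum identity and the boundary condition give
\begin{align*}
\partial_t\mathcal M_y={}&4\int\nabla^2a_y(\nabla w,\nabla\bar w)+8\pi|w(y)|^2+2\int_{\partial\Omega}|\partial_nw|^2\partial_na_y\\
&+2\int\nabla a_y\cdot\{F(v)+e,w\}.
\end{align*}
Now differentiate $\mathcal M=\int\mathcal M_y|w(y)|^2dy$, which is $O(\fm\fp)$. The mass current $\mathbf j=2\Im(\bar w\nabla w)$ contributes
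\[
-\iint\nabla_x^2|x-y|\,\big(\mathbf j(x),\mathbf j(y)\big)\,dx\,dy.
\]
By Cauchy--Schwarz and symmetry, the Hessian term dominates this contribution. The mass source satisfies $|\Im((F(v)+e)\bar w)|\le|\ell|h+|ew|$. Therefore
\begin{equation}\label{Mder}
8\pi\|w\|_4^4+2\iint|w(y)|^2\,\nabla a_y\cdot\{F(v)+e,w\}\,dx\,dy\le\partial_t\mathcal M+C\fp\big(\|\ell\|_\infty\|h\|_1+\|ew\|_1\big).
\end{equation}

Integration by parts gives
\[
\int\nabla a_y\cdot\{f,g\}=\Re\int f\,(2\nabla a_y\cdot\nabla\bar g+\bar g\Delta a_y).
\]
By Hardy's inequality, $|\int\nabla a_y\cdot\{e,w\}|\lesssim\|e\|_{r'}\|\nabla w\|_r$. For the other bracket, write
\[
\{F(v),w\}=-\tfrac\alpha{\alpha+2}\nabla\big(|v|^{\alpha+2}-|\ell|^{\alpha+2}\big)-\{F(v)-F(\ell),\ell\}.
\]
We have $|F(v)-F(\ell)|\lesssim h$ and $|v|^{\alpha+2}-|\ell|^{\alpha+2}\ge|w|^{\alpha+2}-C|\ell|h$. Lemma \ref{Llin}(i) gives $|\nabla\ell|\lesssim(L+\Delta a_y)\|\ell\|_\infty$. Hence
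\[
\int\nabla a_y\cdot\{F(v),w\}\ge\int\Delta a_y\Big(\tfrac\alpha{\alpha+2}|w|^{\alpha+2}-C\|\ell\|_\infty h\Big)-CL\|\ell\|_\infty\|h\|_1 .
\]
Outside $B(0,1/L)\cup B(y,1/L)$ we have $\Delta a_y\lesssim L$. On this union, $\Delta a_y$ has integral $O(L^{-2})$, and Young's inequality bounds the expression in parentheses from below by $-C\|\ell\|_\infty^{\alpha+2}$. So the right side is at least
\[
-CL\|\ell\|_\infty\|h\|_1-CL^{-2}\|\ell\|_\infty^{\alpha+2}.
\]
Integrating \eqref{Mder} in time and using \eqref{mass} proves the claim for finite $N$.

Suppose $s\ge\frac12$, take $r=2$, and let $N\to\infty$. By \eqref{chain} and dominated convergence,
\[
\|e\|_{L^1_tL^2_x}\lesssim\|P_{>N}F(u)\|_{L^1_tL^2_x}+\|u\|^\alpha_{L^{\alpha+1}_tL^{r_2}_x}\|u_{>N}\|_{L^{\alpha+1}_tL^{r_1}_x}=o(N^{-s}).
\]
Also $\|\nabla w\|_{L^\infty_tL^2_x}=O(N^{1/2})$, so both terms containing $e$ tend to zero. Finally $\cR_N\to\cR_\infty$, because $u-\ell\in C_t(L^2\cap L^{\alpha+1})$ and $|\ell|^\alpha\in L^\infty_tL^2_x$.
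\end{proof}

\section{Reduction to spontaneous solutions}\label{S4}

\subsection{Parameters and the reduction}
Fix $E\ge2$. Let $\varepsilon\in(0,\frac1{100}]$ be small, depending only on $\alpha$. Then let $C_0$ be large, depending on $\alpha$, $\Omega$ and $\varepsilon$. Choose a dyadic $T\sim E^{C_0}$ and set
\[
\eta=T^{-\varepsilon},\qquad\Gamma=T^{\lceil100/(s\kappa)\rceil},\qquad T_1=\Gamma^{10},\qquad\Lambda=\Gamma^{11}.
\]
Constants $c,C$ do not depend on $E$, $\varepsilon$ or $C_0$. We write
\[
X\la Y\quad\text{if}\quad X\le(E\log T)^CY .
\]
Any fixed negative power of $T$ absorbs this factor once $C_0$ is large. A sum over frequencies between $T^{-C}$ and $T^C$ has $\la1$ terms.

\begin{definition}
A pair $(t,N)$ is a \emph{bubble} of $u$ if $\|u_N(t)\|_\infty>\eta N^\kappa$.

Let $u$ be a solution on $[t_-,0]$, on some dilate of $\Omega$, that is bounded by $E$ in $\dot H^s_D$. We call $u$ \emph{normalized} if $(0,1)$ is a bubble and the following hold:
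\begin{itemize}
\item if $s\ge\frac12$ and $t_-\le-\Lambda$, there is no bubble with $\Gamma^{-1}\le N<1$;
\item if $s<\frac12$, there is no bubble with $N>1$.
\end{itemize}
We call $u$ \emph{spontaneous} if it is normalized, $t_-\le-\Lambda$, and
\begin{equation}\label{spont}
\|U(t-t_-)u_N(t_-)\|_\infty\le\Lambda^{-1}\quad\text{for }-\Lambda\le t\le0,\ \ \Gamma^{-1}\le N\le\Gamma .
\end{equation}
\end{definition}

\begin{theorem}[Reduction]\label{Tred}
If there are no spontaneous solutions, then Theorem \ref{T1} holds.
\end{theorem}

When $s<\frac12$, Lemma \ref{Lloc} applies to a normalized solution on every interval of length at most $\eta$. In that case, therefore,
\begin{equation}\label{unit}
\int_J\big(\|u\|_6^2+\|A^{s/2}u\|_6^2\big)dt\la\eta^{-1}\qquad\text{whenever }|J|\le1 .
\end{equation}

\begin{lemma}\label{Lpers}
If $u$ is normalized and not spontaneous, then $N^s\|u_N(t_-)\|_2\ge\Lambda^{-C}$ for some $N\in[\Lambda^{-C},\Lambda]$.
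\end{lemma}

\begin{proof}
If $t_-\le-\Lambda$, then \eqref{spont} fails, and Bernstein's inequality gives the claim.

Otherwise, take $L$ with $L^\kappa\sim\Lambda^{-3}$ and let $w=u-U(t-t_-)u_{\le L}(t_-)$. By \eqref{dmass},
\[
\big|\partial_t\|w\|_2^2\big|\la L^\kappa\|w\|_3.
\]
If $s\ge\frac12$, then $\|w\|_3\la1+\|w\|_2$. If $s<\frac12$, then $\|w\|_3\la1+\|u\|_6$, and we use \eqref{unit}. In either case,
\[
\|w(0)\|_2^2\le2\|u_{>L}(t_-)\|_2^2+\Lambda^{-1}.
\]
Since $P_1w(0)=u_1(0)$, it follows that $\|u_{>L}(t_-)\|_2\gtrsim\eta$. The frequencies above $\Gamma$ contribute only $O(E\Gamma^{-s})$, so some $N\in[L,\Gamma]$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tred}]
We may assume that $I$ is compact. For a compact interval $J\subset I$, let
\[
\mathcal N(J)=\{N:\ N^2|J|>\eta,\text{ and }(t,N)\text{ is a bubble for some }t\in J\}.
\]
This set is finite, since $u\in C_t\dot H^s_D$, and it increases with $J$. If it is empty, then $\|u\|_{S(J)}\lesssim E$ by Lemma \ref{Lloc}. Otherwise, let $N(J)$ be its minimum if $s\ge\frac12$, and its maximum if $s<\frac12$.

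Let $t_0,t_*\in J$, and suppose that $(t_0,N(J))$ is a bubble. Restrict $u$ to the interval between $t_*$ and $t_0$. After a time translation, the scaling \eqref{scaling}, and time reversal if $t_*>t_0$, this restriction is normalized. By assumption, it is not spontaneous.

\textbf{Step 1. Subdivision.} We claim that $J$ is a union of at most $\Lambda^7$ compact intervals $J'$ with $N(J)\notin\mathcal N(J')$.

Rescale so that $N(J)=1$, and let $t_-=\min J$. For $\Gamma^{-1}\le N\le\Gamma$, put $g_N(t)=\|U(t-t_-)u_N(t_-)\|_\infty$. By the Bernstein and Strichartz inequalities, each $g_N$ is $\Lambda$-Lipschitz, and $\sum_N\int_\R g_N^2\le\Lambda$. For every bubble $(t_0,1)$ with $t_0\in J$ and $t_0\ge t_-+\Lambda$, the failure of \eqref{spont} gives
\[
\sum_N\int_{t_0-\Lambda}^{t_0}g_N^2\gtrsim\Lambda^{-4}.
\]
So the times of the bubbles at frequency one are covered by $O(\Lambda^5)$ intervals of length $2\Lambda$. Cut these into pieces of length at most $\eta$, and add the closures of the complementary intervals. The set of bubble times is open, so this proves the claim.

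\textbf{Step 2. The number of generations.} Starting from $I$, repeat Step 1 on every interval with $\mathcal N\ne\emptyset$. Consider a resulting chain $J_1\supset\dots\supset J_k$ with $\mathcal N(J_k)\ne\emptyset$, and pick $t_*\in J_k$. The frequencies $N(J_i)$ are distinct. By Lemma \ref{Lpers}, within a factor $\Lambda^C$ of each of them there is an $N$ with $N^s\|u_N(t_*)\|_2\ge\Lambda^{-C}$. Since $\|u(t_*)\|_{\dot H^s_D}\le E$, we get $k\le\Lambda^C$.

The process thus ends with at most $\exp(\Lambda^C)$ intervals, and the $S$ norm is $O(E)$ on each of them. As $\Lambda$ is bounded by a fixed power of $E$, Theorem \ref{T1} follows.
\end{proof}

\subsection{Properties of spontaneous solutions}
In the rest of the paper, $u$ is a spontaneous solution, and we seek a contradiction.

\begin{lemma}[Reduced Duhamel formula]\label{LDuh}
Let $\Gamma^{-1}\le N\le\Gamma$ and $-\Lambda\le t'\le t_1\le t\le0$, with $t-t'\ge T_1$. Then
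\[
U(t-t_1)u_N(t_1)=-i\int_{t'}^{t_1}U(t-\tau)F_N(\tau)\,d\tau+O_{L^6\cap L^\infty}(\Gamma^{-2}).
\]
\end{lemma}

\begin{proof}
On unit intervals, $\int\|F_N\|_1dt\la\Gamma$. For $s\ge\frac12$, this is Lemma \ref{Lnl}(i). For $s<\frac12$, it follows from $\|F(u)\|_1\le\|u\|_p^\alpha\|u\|_3$ and \eqref{unit}.

The remainder is $R=U(t-t')u_N(t')$. Duhamel's formula from $t_-$, together with \eqref{spont} and Theorem \ref{Tdisp}, gives
\[
\|R\|_\infty\la\Lambda^{-1}+\Gamma T_1^{-1/2}\la\Gamma^{-4}.
\]
Since $\|R\|_2\la\Gamma^{3/2}$, interpolation gives $\|R\|_6\la\Gamma^{-13/6}$.
\end{proof}

For integers $1\le j\le T^4$ and functions $f(t)\ge0$, set
\[
W_j=[-jT_1,0],\qquad[f]_j=\sup\Big\{\frac1T\int_Jf:\ J\subset W_j\text{ an interval},\ |J|=T\Big\}.
\]
All indices used below are $O(T^2)$. We will need two elementary facts.

\smallskip\noindent\textbf{Iteration.} Suppose that $0\le D_j\le T^C$ for all $j$, and that $D_j\le\frac12D_{j+k}+B$ for $j_0\le j<j_0+kT$. Then $D_{j_0}\le2B+T^{-1}$.

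\smallskip\noindent\textbf{Good times.} Every interval of length $T$ in $W_j$ contains a time $t_1$ such that, for all nonincreasing $\varphi\ge0$,
\begin{equation}\label{good}
f(t_1)\lesssim[f]_j,\qquad\int_{W_j}\varphi(|t-t_1|)f(t)\,dt\lesssim[f]_j\int_0^\infty\varphi .
\end{equation}
Indeed, the weak $(1,1)$ maximal inequality provides a Lebesgue point at which all averages of $f1_{W_j}$ of radius at most $T$ are $O([f]_j)$. Larger radii are controlled by the definition of $[f]_j$.

\section{The case $\frac12\le s_c<\frac32$}\label{S5}

In this section $\alpha\ge2$. Our goal is the following.

\begin{theorem}\label{Ttop}
There are no spontaneous solutions when $\frac12\le s<\frac32$.
\end{theorem}

Fix $M_0\sim\Gamma^{-1/6}$, and let $\omega(N)=\min\{1,(N/M_0)^s\}$; a weight of this form also appears in \cite{LX}. Define
\begin{gather*}
\mu(t)=\|u_{>1/2}(t)\|_{\alpha+1}^{\alpha+1},\qquad\Phi(t)=T^{-1}+\sup_{N\ge1/\Gamma}\omega(N)\|F_N(t)\|_1,\\
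\Psi(t)=\int_0^{T_1}\frac{\Phi(t-\tau)}{1+\tau}\,d\tau,\qquad D_j=[\Phi]_j+[\mu]_j .
\end{gather*}
Note that $[\Psi]_j\la[\Phi]_{j+1}$. Both $\alpha+1$ and $\frac{3\alpha-1}2$ lie in $[2,p]$, so H\"older's inequality gives
\begin{equation}\label{mu}
\mu\la\min\{1,\|u_{>1/2}\|_4^{4/3}\}.
\end{equation}

\begin{lemma}[Low-frequency decay]\label{Llow}
We have $D_j\la1$ and $D_j\la T^{-1}+[\mu]_j+\eta^{1/3}D_{j+1}$.
\end{lemma}

\begin{proof}
By H\"older's inequality,
\[
\|g\|^{\alpha+1}_{\alpha+1}\le\|g\|_6\|g\|_2^{5/3}\|g\|_\infty^{\alpha-5/3},\qquad\|g\|^\alpha_{2\alpha}\le\|g\|_6\|g\|_2^{2/3}\|g\|_\infty^{\alpha-5/3}.
\]
Since $\alpha-\frac53\ge\frac13$, every $f$ with $\|f\|_{\dot H^s_D}\le E$ therefore satisfies
\begin{equation}\label{holder}
\|f_M\|^{\alpha+1}_{\alpha+1}+M^{-s}\|f_M\|^\alpha_{2\alpha}\la\big(M^{-\kappa}\|f_M\|_\infty\big)^{1/3}M^{-1/2}\|f_M\|_6 .
\end{equation}
Lemma \ref{LDuh} with $t'=t-T_1$ and \eqref{disp6} give
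\begin{equation}\label{L6}
\omega(M)M^{-1/2}\|U(t-t_1)u_M(t_1)\|_6\lesssim(1+M^2)\Psi(t)
\end{equation}
for $\Gamma^{-1}\le M\le\Gamma$ and $t-T_1\le t_1\le t$.

Apply Lemma \ref{Lnl}(i) with $\Gamma^{-1}\le N\le\frac12$. There are no bubbles at frequencies in $[\Gamma^{-1},1)$, so \eqref{holder} yields
\[
\sup_{N'\ge N}\|F_{N'}\|_1\la\mu+N^{-s}\Gamma^{-1/2}+\eta^{1/3}\sum_{1/\Gamma<M<1}\min\{1,(M/N)^s\}M^{-1/2}\|u_M\|_6 .
\]
The middle term comes from $u_{\le1/\Gamma}$. We have $\omega(N)\min\{1,(M/N)^s\}\le\omega(M)$ and $\omega(N)N^{-s}\Gamma^{-1/2}\le T^{-1}$. Hence \eqref{L6} with $t_1=t$ gives
\[
\Phi\la T^{-1}+\mu+\eta^{1/3}\Psi .
\]
Averaging proves the second claim. The same inequality gives
\[
\sup_{W_j}\Phi\le\tfrac12\sup_{W_{j+1}}\Phi+(E\log T)^C.
\]
As $\Phi\la\Gamma$ by Lemma \ref{Lnl}(i), iteration proves the first claim.
\end{proof}

\begin{lemma}\label{Lwave}
Let $[t_2-T,t_2]\subset W_j$. There is $t_1\in[t_2-2T,t_2-T]$ such that, for $\eta\le L\le T$, the quantities of Section \ref{S3} on $[t_1,t_2]$ satisfy
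\[
\|\ell(t)\|_\infty\la D_{j+3}(t-t_1)^{-1/2},\qquad\cR_\infty\la(1+L^2)T^{1/2}D_{j+3}^2 .
\]
\end{lemma}

\begin{proof}
Choose $t_1$ to be a good time for $\Phi+\mu+\Psi$ on $W_{j+2}$. Write $\ell=\ell^{\rm lo}+\sum_{M_0<M\le L}\ell^M$, where
\[
\ell^{\rm lo}=U(t-t_1)u_{\le M_0}(t_1),\qquad\ell^M=U(t-t_1)u_M(t_1).
\]
By Bernstein's inequality and the choice of $\Gamma$, we have $\|\ell^{\rm lo}\|_\infty+\|\ell^{\rm lo}\|^\alpha_{2\alpha}\le T^{-3}$. Lemma \ref{LDuh} and Theorem \ref{Tdisp} give
\[
\|\ell^M(t)\|_\infty\lesssim\Gamma^{-2}+\int_{t-T_1}^{t_1}(t-\tau)^{-3/2}\Phi(\tau)\,d\tau .
\]
The first estimate now follows from \eqref{good} and $D_{j+3}\ge T^{-1}$.

By Duhamel's formula, Bernstein's inequality and Lemma \ref{Lnl}(i),
\[
\|u_{\le M}(t)-U(t-t_1)u_{\le M}(t_1)\|_2\la TM^{2-s}.
\]
Taking $M=1$ shows that $w=u-\ell$ satisfies $\|w\|_2\la T$. Taking $M=M_0$ shows that $\|u_{\le M_0}-\ell^{\rm lo}\|_{\alpha+1}\le T^{-3}$. Consequently, by \eqref{holder} and \eqref{L6},
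\begin{align*}
\|h\|_1&\lesssim\|w\|^{\alpha+1}_{\alpha+1}+\|\ell-\ell^{\rm lo}\|^{\alpha+1}_{\alpha+1}+\|w\|_2\|\ell^{\rm lo}\|^\alpha_{2\alpha}\\
&\la T^{-2}+\mu+\sum_{M_0<M<1}\|u_M\|^{\alpha+1}_{\alpha+1}+\sum_{M_0<M\le L}\|\ell^M\|^{\alpha+1}_{\alpha+1}\la\mu+(1+L^2)\Psi .
\end{align*}
Multiply by $\|\ell\|_\infty$, integrate, and use \eqref{good} with $\varphi(\tau)=\tau^{-1/2}1_{\tau\le2T}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Ttop}]
Apply Proposition \ref{PM} on the interval from Lemma \ref{Lwave}, with $N=\infty$ and $\eta\le L<2\eta$. Then
\[
\fm\la\fm_0:=\eta^{-3}+T^{1/2}D_{j+3}^2 .
\]
Splitting at frequency $L$ gives $\fp\la L\fm+L^{1-2s}\la\eta\fm_0$. Also $\|\ell\|_\infty\la\min\{1,(t-t_1)^{-1/2}\}$, so
\[
L^{-2}\int_{t_1}^{t_2}\|\ell\|_\infty^{\alpha+2}dt\la\eta^{-2}\le\eta\fm_0.
\]
Thus $\int\|w\|_4^4\,dt\la\eta\fm_0^2$. Since $u_{>1/2}=w_{>1/2}$, we conclude from \eqref{mu} that
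\[
T[\mu]_j^3\la\eta^{-5}+\eta TD_{j+3}^4 .
\]
Together with both parts of Lemma \ref{Llow}, this gives $D_j\la\eta^{-2}T^{-1/3}+\eta^{1/3}D_{j+3}$. By iteration,
\[
D_4\la\eta^{-2}T^{-1/3}.
\]

Now use Lemma \ref{Lwave} with $j=1$, $t_2=0$ and $L\sim\eta^{-4}$. It gives $\|\ell(0)\|_\infty\la T^{-1/2}$. By \eqref{mass} and $\varepsilon\le\frac1{100}$,
\[
\|w(0)\|_2^2\la L^{-2s}+\eta^{-12}T^{-1/6}\la\eta^4 .
\]
Hence $\eta<\|u_1(0)\|_\infty\lesssim\|w(0)\|_2+\|\ell(0)\|_\infty\la\eta^2$. This is impossible when $C_0$ is large.
\end{proof}

\section{The case $0<s_c<\frac12$}\label{S6}

Here $\frac43<\alpha<2$. Recall \eqref{rho}, and put
\[
d=\tfrac12-s,\qquad\beta=\frac d{1+4d},\qquad\gamma=\frac d{1-s},\qquad\nu=\frac{d^3}{100}.
\]
Then $\kappa=1+d$ and $0<\beta<\gamma<1$. Since $p<\alpha+1<4$, interpolation gives
\begin{equation}\label{interp}
\|f\|^{\alpha+1}_{\alpha+1}\la\min\{\|f\|_4^{4\beta},\|f\|_6^\gamma\}\qquad\text{if }\|f\|_p\lesssim E .
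\end{equation}

\subsection{Long-time Strichartz estimates}
Define
\[
m(N)=\min\{N^\rho,T^2N^{s/2}\},\qquad b(t)=\sum_Nm(N)\|u_N(t)\|_6,\qquad Z_j=\big[\|u_{\le2}\|_4^4\big]_j .
\]
We have $m(N)=N^\rho$ for $N\le4T$, and
\[
(N/M)^{s/2}\le m(N)/m(M)\le(N/M)^\rho\qquad\text{for }M\le N.
\]
Also $\|u_{\le2}\|_4\la1$, and $[b^2]_j\le T^C$ by \eqref{unit}.

\begin{proposition}[Long-time Strichartz estimate]\label{PLT}
If $\varepsilon$ is small enough, depending on $\alpha$, then
\[
[b+b^2]_j\le T^\nu\big(Z_{j+T}+T^{-2/3}\big).
\]
\end{proposition}

Fix $q\in(1,2]$, on which constants may now depend. Write $|f|_j=[f^q]_j^{1/q}$ and, for the index $j$ under consideration,
\[
\mathcal D_NG(t)=\int_{-(j+1)T_1}^tU(t-\tau)P_NG(\tau)\,d\tau .
\]
By \eqref{disp6} and Minkowski's inequality,
\begin{equation}\label{basic}
\big|\|\mathcal D_NG\|_6\big|_j\la\big|\|G\|_{6/5}\big|_{j+1}\qquad\text{for }N\le\Gamma .
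\end{equation}
This bound has no smallness when a fast wave crosses a much wider bubble. The next lemma supplies it.

\begin{lemma}\label{Lgain}
Let $1\le K\le T^{1/12}$, $T^{-1/3}\le N\le\Gamma$ and $T^{-4}\le M\le N/K^4$. Divide $W_{j+1}$ into consecutive intervals $I_k$ of equal length $\tau_0\sim K/(MN)$. Suppose that for $t\in I_k$, the function $H(t)$ is supported in a cube $Q_k$ of side $1/M$. Then
\[
\big|\|\mathcal D_NH\|_6\big|_j\la K^{-\frac1{3q'}}M^{-2}\big|\|H\|_6\big|_{j+1}.
\]
\end{lemma}

\begin{proof}
Let $H_k=(\tau_0^{-1}\int_{I_k}\|H\|_6^q\,dt)^{1/q}$. Considering the cases $\tau_0\le T$ and $\tau_0>T$ separately, we see that
\begin{equation}\label{step}
\Big|\sum_kH_k1_{I_k}\Big|_{j+1}\lesssim\big|\|H\|_6\big|_{j+1}.
\end{equation}
The support condition gives $\|H\|_2\le M^{-1}\|H\|_6$ and $\|H\|_1\le M^{-5/2}\|H\|_6$.

For $t\in I_k$, consider first the part of the integral over $I_{k-1}\cup I_k$. By the Strichartz estimate, its $L^2_tL^6_x$ norm on $I_k$ is $\lesssim M^{-1}\tau_0(H_{k-1}+H_k)$. By H\"older's inequality and \eqref{step}, it contributes to the left side at most $\big|\|H\|_6\big|_{j+1}$ times
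\[
\frac{CM^{-1}\tau_0}{\min\{\tau_0,T\}^{1/2}}\lesssim M^{-2}\Big(\sqrt{KM/N}+\frac K{N\sqrt T}\Big)\lesssim K^{-1}M^{-2}.
\]

For the remaining intervals, let $g_k=\int_{I_k}U(-\tau)P_NH(\tau)\,d\tau$. The dual of Lemma \ref{Llin}(ii) gives
\[
\|g_k\|_2\lesssim(MN)^{-1/q'}M^{-1}\tau_0^{1/q}H_k\sim K^{-1/q'}M^{-1}\tau_0H_k .
\]
For $t\in I_{k+n}$ with $n\ge2$, Theorem \ref{Tdisp} gives $\|U(t)g_k\|_\infty\lesssim(n\tau_0)^{-3/2}M^{-5/2}\tau_0H_k$. Interpolating,
\[
\|U(t)g_k\|_6\lesssim n^{-1}K^{-\frac1{3q'}}M^{-2}H_k .
\]
Sum over $n\le T^C$ and use \eqref{step}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PLT}]
Choose a dyadic $\delta$ with $\delta^3\sim\eta^{\alpha-4/3}$, and let $K=(\eta^2\delta^3)^{-3q'}$. Then $K\le T^{1/12}$ for small $\varepsilon$. We will prove that
\begin{equation}\label{recur}
|b|_j\la\delta^c|b|_{j+1}+\eta^{-C}Z_{j+1}^{1/q}+T^{-2/3}.
\end{equation}

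The frequencies $N<T^{-1/3}$ contribute $\la T^{-2/3}$ to $b$, since $\|u_N\|_6\la N^{1-s}$. The frequencies $N>\Gamma$ contribute $\la T^2\Gamma^{-s/2}\eta^{-1/2}\le T^{-1}$ to $|b|_j$, by \eqref{unit}. In view of Lemma \ref{LDuh}, it remains to bound $m(N)\big|\|\mathcal D_NF(u)\|_6\big|_j$ by the right side of \eqref{recur} for each $N\in[T^{-1/3},\Gamma]$.

\textbf{Step 1. Decomposition of the nonlinearity.} By Lemma \ref{Lnl}(ii) and H\"older's inequality,
\begin{gather*}
m(N)\|P_NF(u_{\le\delta N})\|_{6/5}\la m(N)N^{-2}\|Au_{\le\delta N}\|_6\lesssim\delta^{2-\rho}b,\\
m(N)\|F(u)-F(u_{\le N/\delta})\|_{6/5}\la m(N)\|u_{>N/\delta}\|_6\le\delta^{s/2}b .
\end{gather*}
Both terms are acceptable by \eqref{basic}.

Let $f=u_{\le N/\delta}-u_{\le\delta N}$. Then
\begin{equation}\label{fb}
m(N)\|f\|_6\le\delta^{-2}b,\qquad\|f\|_6\la\delta^{-1}N^{1-s},\qquad m(N)\|f\|_2\la\delta^{-1}T^2 .
\end{equation}
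The rest of the nonlinearity obeys
\[
|F(u_{\le N/\delta})-F(u_{\le\delta N})|\la|u_{\le T^{-4}}|^\alpha|f|+\sum_{T^{-4}<M\le N/\delta}|u_M|^\alpha|f| .
\]
A function dominated by a finite sum splits into pieces dominated by the summands. Both \eqref{basic} and Lemma \ref{Lgain} use only the modulus of the source, so we may treat each summand separately.

The first summand is acceptable. Indeed, $\|u_{\le T^{-4}}\|_{3\alpha}^\alpha\la T^{-4}$, and we combine this with the last bound in \eqref{fb}.

For the others, let $\mathcal B_M(t)=\{x:|u_M(t,x)|>\eta M^\kappa\}$. Then
\begin{equation}\label{small}
\big\||u_M(t)|^\alpha1_{\mathcal B_M(t)^c}\big\|_{3/2}\le(\eta M^\kappa)^{\alpha-4/3}\|u_M(t)\|_2^{4/3}\la\delta^3 .
\end{equation}
By \eqref{basic} and \eqref{fb}, a potential of this size contributes $\la\delta|b|_{j+1}$.

\textbf{Step 2. The terms with $M>N/K^4$.} By \eqref{small}, only $\mathcal B_M(t)$ matters. If this set is nonempty, then $(t,M)$ is a bubble. So $M\le1$, and Bernstein's inequality gives $\eta^4M^{3-4s}\lesssim\|u_{\le2}(t)\|_4^4$. Since $3-4s\le\rho+1-s\le3$, at such times
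\[
m(N)\big\||u_M|^\alpha f\big\|_{6/5}\la\delta^{-1}N^{\rho+1-s}\le\delta^{-1}K^{12}M^{3-4s}\lesssim\eta^{-C}\|u_{\le2}\|_4^4 .
\]
As $\|u_{\le2}\|_4\la1$, the contribution is $\la\eta^{-C}Z_{j+1}^{1/q}$.

\textbf{Step 3. The terms with $M\le N/K^4$.} Take the intervals $I_k$ of Lemma \ref{Lgain}, with left endpoints $t_k$. On $I_k$,
\begin{equation}\label{freeze}
|u_M(t)|^\alpha\la|u_M(t)-u_M(t_k)|^\alpha+|u_M(t_k)|^\alpha1_{\mathcal B_M(t_k)^c}+M^21_{\mathcal B_M(t_k)} .
\end{equation}
The middle term is covered by \eqref{small}.

For the first term, the equation gives $\|\partial_tu_M\|_p\la M^2+M^{2-d}\|F(u)\|_1$. By \eqref{interp},
\[
\|F(u)\|_1\la N^d(1+N^{s-1}\|u_{>N}\|_6).
\]
Moreover, $\tau_0M^{2-d}N^d\sim K(M/N)^{1-d}\le K^{-1}$. Since $\alpha>1$ and $\|u_M\|_p\la1$, we obtain
\[
\|u_M(t)-u_M(t_k)\|_p^\alpha\la K^{-1}\Big(1+\frac{N^{s-1}}{\tau_0}\int_{I_k}\|u_{>N}\|_6\Big).
\]
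Multiply by $m(N)\|f\|_6$, and use the first two bounds in \eqref{fb} for the two summands, respectively. The result is
\[
\la K^{-1}\delta^{-2}\Big(b+\frac1{\tau_0}\int_{I_k}b\Big).
\]
By \eqref{basic} and the analogue of \eqref{step} for $b$, the contribution is $\la\delta|b|_{j+1}$.

For the last term in \eqref{freeze}, tile $\R^3$ by cubes $Q$ of side $1/M$. By \eqref{kernel},
\[
\sum_Q\|u_M\|^2_{L^\infty(Q)}\lesssim M^3\|u_M\|_2^2\la M^{2\kappa}.
\]
So $\mathcal B_M(t_k)$ meets $\la\eta^{-2}$ cubes. The corresponding source is thus a sum of $\la\eta^{-2}$ functions $H$ as in Lemma \ref{Lgain}, each with $|H|\la M^2|f|$. Their total contribution is
\[
\la\eta^{-2}K^{-\frac1{3q'}}\delta^{-2}|b|_{j+1}=\delta|b|_{j+1}.
\]
This proves \eqref{recur}.

\textbf{Step 4. Conclusion.} Iteration gives $|b|_j\la\eta^{-C}Z_{j+T}^{1/q}+T^{-2/3}$. Use this for $q=2$ and for $q'=2/\nu$. In the latter case, $Z^{1/q}\le T^{\nu/2}(Z+T^{-1})$ for every $Z\ge0$. The exponent $C$ does not depend on $\varepsilon$, so the proposition follows when $\varepsilon$ is small.
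\end{proof}

\subsection{A frequency-localized interaction Morawetz inequality}
For $N\le4T$, let $v=u_{\le N}$ and
\[
e=P_{\le N}F(u)-F(v)=P_{\le N}(F(u)-F(v))-P_{>N}F(v).
\]
We have $\|F(u)-F(v)\|_{6/5}\la N^{-\rho}b$ and $\|Av\|_6\lesssim N^{2-\rho}b$. Lemma \ref{Lnl}(ii) and Bernstein's inequality, applied to each dyadic piece of $P_{>N}F(v)$, therefore give
\begin{equation}\label{err}
\|F_N\|_{6/5}+\|e\|_{6/5}+N^{\vartheta-1}\|e\|_{r_*'}+N^{-2}\|Av+F(v)\|_6\la N^{-\rho}b .
\end{equation}

\begin{proposition}\label{Psparse}
We have $[b+b^2]_2\lesssim T^{-\frac12-9\nu}$.
\end{proposition}

\begin{proof}
Let $z_j=T^{1/2}Z_j+T^{-10\nu}$. Fix $j$ and write $z=z_{j+T}$. Then $z\la T^{1/2}$, and Proposition \ref{PLT} gives
\begin{equation}\label{bz}
[b+b^2]_j\le T^{\nu-\frac12}z .
\end{equation}
Put $\fm_0=T^{(1-d-\beta)/2+\nu}(1+z)^\beta$, so that $1\le\fm_0\le T^{1/2}$. We apply Proposition \ref{PM} on an interval $J\subset W_j$ of length $T$, with
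\[
L\sim T^{-1/2},\qquad N\sim T^{2\nu}\fm_0,\qquad r=r_*.
\]

By Bernstein's inequality,
\[
\|\ell\|_\infty\la T^{-\frac{1+d}2},\qquad\|\ell\|^{\alpha+1}_{\alpha+1}\la T^{-\frac d2},\qquad\|\ell\|_4^4\la T^{-\frac12-2d},\qquad\|u_{>L}\|_2^2\la T^{\frac12-d}.
\]
Apply \eqref{interp} to $u_{\le2}$ and to $u_{>2}$. With \eqref{bz}, this gives
\[
\big[\|u\|^{\alpha+1}_{\alpha+1}\big]_j\la Z_j^\beta+[b]_j^\gamma\la T^\nu(T^{-1/2}z)^\beta .
\]
For every frequency cutoff, finite or infinite, $\|h\|_1\lesssim\|u\|^{\alpha+1}_{\alpha+1}+\|\ell\|^{\alpha+1}_{\alpha+1}$. It follows that
\[
\fm\la\fm_0,\qquad L\fm+L^{-2}\int_J\|\ell\|_\infty^{\alpha+2}dt\la1,\qquad\fp\la N^{2d}.
\]

Next, $\|A^{1/2}w\|_2\la N^{1-s}$ and $\|w\|_6+\|A^{1/2}w\|_6\la1+b$. Since $r_*<3$, interpolation and Theorem \ref{Teq} give $\|\nabla w\|_{r_*}\la N^{(1-s)(1-\vartheta)}(1+b)$. By \eqref{rho}, \eqref{err} and $2d-\rho\le-1$,
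\[
\|e\|_{r_*'}\|\nabla w\|_{r_*}+\fp\|ew\|_1\la N^{-1}(b+b^2).
\]
Proposition \ref{PM} and \eqref{bz} now yield
\[
\int_J\|w\|_4^4\,dt\la\fm_0N^{2d}+\fm_0N^{-1}T^{\frac12+\nu}z\lesssim T^{2\nu}\fm_0^{1+2d}+T^{\frac12-\nu}z .
\]

The gain comes from the identity
\[
\tfrac12(1-d-\beta)(1+2d)=\frac12-\frac{4d^3}{1+4d}\le\frac12-100\nu .
\]
Since $\beta(1+2d)\le1$, it shows that $T^{2\nu}\fm_0^{1+2d}\le T^{\frac12-96\nu}(1+z)$. Using $\|u_{\le2}\|_4\lesssim\|w\|_4+\|\ell\|_4$, we get
\[
T^{1/2}Z_j\la T^{-96\nu}+T^{-\nu}z_{j+T}.
\]
Thus $z_j\le\frac12z_{j+T}+2T^{-10\nu}$. Iteration gives $z_{T+2}\lesssim T^{-10\nu}$, and \eqref{bz} with $j=2$ finishes the proof.
\end{proof}

\subsection{Exclusion of spontaneous solutions}

\begin{theorem}\label{Tbot}
There are no spontaneous solutions when $0<s<\frac12$.
\end{theorem}

\begin{proof}
Let $B=T^{-\frac12-9\nu}$, and choose a good time $t_1\in[-T,0]$ for $b$ on $W_2$. We now subtract the linear evolution of the \emph{high} frequencies. Let $L\sim\eta^5$ and $v=u_{\le T}$, and set
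\[
\ell^M=U(t-t_1)u_M(t_1),\qquad\tilde\ell=\sum_{L<M\le T}\ell^M,\qquad\mathcal E=\tfrac12\|\nabla(v-\tilde\ell)\|_2^2+\tfrac1{\alpha+2}\|v\|^{\alpha+2}_{\alpha+2}.
\]

At time $t_1$, we have $v-\tilde\ell=u_{\le L}$. Also $b(t_1)\lesssim B$, by \eqref{good} and Proposition \ref{Psparse}. Since $\|v\|^{\alpha+2}_{\alpha+2}\le\|v\|_p^\alpha\|v\|_6^2$,
\[
\mathcal E(t_1)\la L^{2-2s}+L^{-2\rho}B^2\le L+L^{-4}T^{-1}.
\]

Let $e=P_{\le T}F(u)-F(v)$. The equations for $v$ and $\tilde\ell$ give
\[
\mathcal E'=\Im\langle e,Av+F(v)\rangle-\Im\langle P_{\le T}F(u),A\tilde\ell\rangle .
\]
By \eqref{err}, the first term is $\la T^{2-2\rho}b^2$ in absolute value. Its integral over $[t_1,0]$ is $\la T^{3-2\rho}B\le T^{-1}$.

For the second term, Lemma \ref{LDuh}, \eqref{disp6}, \eqref{err} and \eqref{good} give, for $t_1\le t\le0$,
\[
\|\ell^M(t)\|_6\la\Gamma^{-2}+M^{-\rho}\int_{t-T_1}^{t_1}\min\{M^2,(t_1-\tau)^{-1}\}\,b(\tau)\,d\tau\la M^{-\rho}B .
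\]
Only the pieces $F_{M'}$ with $M/2\le M'\le2M$ interact with $\ell^M$. Using \eqref{err} again,
\[
\int_{t_1}^0|\langle P_{\le T}F(u),A\tilde\ell\rangle|\,dt\la\sum_{L<M\le T}M^{2-2\rho}B\int_{t_1}^0b\,dt\lesssim L^{-2}TB^2=L^{-2}T^{-18\nu}.
\]

For small $\varepsilon$, these bounds give $\mathcal E(0)\la\eta^5$. On the other hand, Bernstein's inequality gives
\[
\mathcal E(0)\gtrsim\|u_1(0)\|_\infty^{\alpha+2}\ge\eta^4.
\]
This is a contradiction when $C_0$ is large.
\end{proof}

Theorems \ref{Tred}, \ref{Ttop} and \ref{Tbot} together prove Theorem \ref{T1}.

\begin{remark}
The closing remark of \cite{LSZ} identifies an obstruction for $s_c<\frac12$: Theorem \ref{Teq} does not apply in $L^6$ at regularity above $\frac12$. In this section, the regularity of $u$ in $L^6$ is measured by powers of the Dirichlet Laplacian. We pass to ordinary gradients only in $L^2$ and $L^{r_*}$, where the equivalence holds because $r_*<3$.
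\end{remark}

\end{document}
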